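# Speed, shape and genealogy of a rapidly adapting population of fixed size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Moran model in which fitness evolves as Brownian motion and selection is linear in fitness. We prove that a population of size $N$ adapts at speed $(24\log N)^{1/3}(1+o(1))$. In equilibrium its fitness distribution is asymptotically Gaussian, and its genealogy converges to the Bolthausen–Sznitman coalescent after a deterministic delay. This establishes the predictions of Tsimring–Levine–Kessler and Neher–Hallatschek for the interacting, fixed-size model.

## 1. Introduction

### 1.1 The model and the theorem

Fix $N\ge3$ and $\gamma\ge0$. The fitnesses $X_1(t),\dots,X_N(t)$ move as independent Brownian motions with generator $\partial_x^2$. For each ordered pair $(i,j)$, at rate
$$\frac{\gamma+(X_i-X_j)_+}{N},$$
individual $j$ is replaced by an offspring of $i$ with fitness $X_i$. This is the model of Yu, Etheridge and Cuthbertson [7] with Brownian mutation. A model with diffusion constant $D$ and neutral resampling rate $r$ reduces to this one, with $\gamma=rD^{-1/3}$, by measuring fitness in units $D^{1/3}$ and time in units $D^{-1/3}$.

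Let $m_t,V_t,R_t,W_t$ be the mean, variance, maximum and range of the fitnesses. The centred configuration $(X_i-m)_i$ converges to a unique stationary law (Lemma 1), which we call *equilibrium*. Put
$$\lambda=(3\log N)^{1/3}.$$

In the Bolthausen–Sznitman coalescent with $b$ blocks, any given $k\ge2$ of them merge at rate $(k-2)!(b-k)!/(b-1)!$.

**Theorem.** *Suppose $\gamma=\gamma_N$ satisfies $\log(1+\gamma)=o(\lambda)$, and let $N\to\infty$.*

**(a) Speed.** *From every initial configuration, $m_t/t\to v_N$ almost surely as $t\to\infty$, where*
$$v_N\sim2\lambda=(24\log N)^{1/3}.$$

**(b) Shape.** *In equilibrium, $V/(2\lambda)\to1$ in $L^1$. In probability, $(R-m)/\lambda^2\to1$,*
$$\frac1N\sum_i\delta_{(X_i-m)/\sqrt{2\lambda}}\Rightarrow\mathcal N(0,1),$$
*and, for $0<y<1$,*
$$\lambda^{-3}\log\#\{i:X_i-m\ge y\lambda^2\}\to(1-y)-\tfrac23(1-y)^{3/2}.$$

**(c) Genealogy.** *Sample $n$ individuals uniformly in equilibrium. Let $T_{ij}$ be the time back to the most recent common ancestor of the $i$th and $j$th. Then*
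$$(T_{ij}/\lambda)_{i<j}\Rightarrow(1+T^{\rm BS}_{ij})_{i<j},$$
*where $T^{\rm BS}_{ij}$ are the pairwise coalescence times of the Bolthausen–Sznitman coalescent.*

In the original units the speed is $v\sim D^{2/3}(24\log N)^{1/3}$. The delay and the coalescent time scale are both $v/(2D)$.

### 1.2 Previous results and what is new

The $(\log N)^{1/3}$ law goes back to Tsimring, Levine and Kessler [1] and was refined in [2,3]. Statement (c) was predicted by Neher and Hallatschek [4]. These derivations are not rigorous.

The closest rigorous results replace the fixed-size population by a branching Brownian motion with a prescribed speed and tuned initial conditions. There Roberts and Schweinsberg [5] proved the Gaussian shape. Liu and Schweinsberg [6] obtained the full profile, whose exponent appears in (b). The genealogy and the passage to fixed population size are both left open in [5]. Champagnat, Méléard, Mirrahimi and Tran [14] recently proved general logarithmic-scale limits for branching populations, and leave competition to future work.

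For fixed-size models with discrete mutations, [7,8] bound the order of the speed. Durrett and Mayberry [9] and Schweinsberg [10] give sharp results when mutations are rare, and [10] includes a delayed Bolthausen–Sznitman limit. In those regimes one fitness class typically dominates, and there is no Gaussian limit. When selection acts by removing the least fit, the Bolthausen–Sznitman genealogy was predicted in [11] and proved for branching Brownian motion with absorption in [12]. Maillard [13] obtained the speed and fluctuations of the corresponding fixed-size system.

To my knowledge, none of (a)–(c), nor even the order of $v_N$, was known for a fixed-size population with diffusive mutation and linear selection. Here the speed is determined by the dynamics, and nothing is assumed about the initial configuration.

The hypothesis covers all fixed $D$ and $r$. It also covers part of the weak-selection regime $\gamma\gg\lambda^2$ that corresponds to [5,6]. It does not cover $\gamma$ growing like a power of $N$.

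### 1.3 Method

For (a) and (b), we find a Lyapunov functional for the variances of the exponentially tilted population (Section 3).

For (c), we couple the front to a branching Brownian motion (Section 4). Because selection is linear, the speed of the common ancestral line of a Poisson sample is essentially twice its expected time until branching. Constant speed therefore forces an exponential branching time, and this identifies the coalescent (Sections 5 and 6).

Poisson sampling and skeleton decompositions are standard tools [17,18]. Deducing a genealogy from a law of large numbers for ancestral paths is reminiscent of the use of Ghirlanda–Guerra identities in [19]. The picture in which the front determines the bulk after a delay comes from [3–6].

### 1.4 Conventions

After Lemma 1, the process is in equilibrium, time runs over $\mathbb R$, and we translate so that $m_0=0$. The $\sigma$-field $\mathcal F_t$ contains the whole past, including the genealogy. By stationarity, any time may serve as the origin.

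An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-c\lambda}$, for some $c>0$ and all large $N$. We write "$U=o(b)$ w.o.p." if, for every $\epsilon>0$, $|U|\le\epsilon b$ w.o.p. Set
$$A_t=\int_0^tm_s\,ds,\qquad \Lambda_t(\theta)=\log\sum_ie^{\theta X_i(t)}.$$
Under $\mathbf E_x$, $Y$ is a Brownian motion with generator $\partial_x^2$ started at $x$.

## 2. Equilibrium and first estimates

For a set $B$ of individuals, let $B_t$ be the set of their descendants at time $t$. Since $(x-y)_+-(y-x)_+=x-y$, the process $\sum_{i\in B_t}f(t,X_i(t))$ has drift
$$\sum_{i\in B_t}\big(\partial_tf+f''+(X_i-m_t)f\big).\tag{1}$$
Its predictable quadratic variation grows at rate at most
$$\sum_{i\in B_t}\big(2|f'|^2+4(\gamma+W_t)|f|^2\big).\tag{2}$$

In particular, $e^{A_t}\sum_{B_t}f$ is a local martingale if $\partial_tf+f''+xf=0$. Nonnegative local martingales are supermartingales. Iterating over finitely many times, we obtain for nonnegative path functionals $H$
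$$E\Big[e^{A_t}\sum_iH(\text{ancestral path of }i\text{ on }[0,t])\,\Big|\,\mathcal F_0\Big]\le\sum_i\mathbf E_{X_i(0)}\big[e^{\int_0^tY}H(Y)\big].\tag{3}$$

**Lemma 1.** *The process does not explode, and the centred configuration converges in total variation to a unique stationary law. With expectations under this law, $m_t/t\to v_N:=EV$ almost surely from every initial state, and*
$$v_N\le\theta+\frac{E(R-m)}\theta\quad(\theta>0),\qquad EW^2\le C(1+\gamma)^2\log^2N.$$

*Proof.* Let $\mathcal A$ be the generator. By (1) and concavity of the logarithm,
$$\mathcal Am=V,\qquad \mathcal A\Lambda(\theta)\le\theta^2+R-m.$$
Thus $\psi=\Lambda(1)-m\ge W/N$ satisfies $\mathcal A\psi\le1+W-W^2/(2N)$.

Consider the event that no replacement occurs before time 1. It shows that, uniformly over starting states with $W\le K$, the centred law at time 1 dominates a multiple of Lebesgue measure on a ball. The Foster–Lyapunov criteria [15] now give non-explosion, convergence to a unique stationary law, and $EW^2<\infty$. The ergodic theorem gives $m_t/t\to EV$.

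Suppose $\Phi$ has bounded first and second derivatives and $\Phi(x+a\mathbf1)=\Phi(x)+\kappa a$. Then $\Phi-\kappa m$ is stationary and integrable, so $E\mathcal A\Phi=\kappa v_N$. Taking $\Phi=\Lambda(\theta)$ proves the first inequality.

For the second, let $\phi(x)=1/(1+e^{-x})$, $\phi_i=\phi(x_i-y)$ and $n=n(y)=\sum_i\phi_i$. Take
$$\Phi=\int_{\mathbb R}\big(F(n(y))+\log(N+1)\operatorname{sgn}y\big)\,dy,\qquad F(n)=\log\frac{1+n}{1+N-n}.$$
Here $\kappa=2\log(N+1)$. Put $\nu=\min(n,N-n)$. Within distance 1 of $n$ in $[0,N]$, we have $F'\ge F'(n)/2$ and $|F''|\le4/(1+\nu)^2$. Also
$$|\phi''|\le\phi',\qquad \sum_i\phi_i'\le\nu,\qquad \frac1N\sum_{i<j}(\phi_i-\phi_j)^2\le\nu.$$
Hence mutation and neutral resampling contribute at least $-C(1+\gamma)\nu/(1+\nu)$ to $\mathcal AF(n)$. Moreover $\int\nu/(1+\nu)\,dy\le W+2\log N+2$.

Selection contributes at least
$$\frac{F'(n)}2\sum_i(x_i-m)\phi_i=\frac{F'(n)}2\,\frac{n(N-n)}N\,(m_+-m_-)\ge0,$$
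where $m_+\ge m\ge m_-$ are the means of the $x_i$ with weights $\phi_i$ and $1-\phi_i$.

Let $y$ lie between the extreme particles. Then $\nu\ge1/2$ and $\sum_i(y-x_i)\phi_i\le(n+1)\log N$, so $m_+\ge y-3\log N$. Likewise $m_-\le y+3\log N$. The selection term is therefore at least $(|y-m|-3\log N)/18$. Integrating over $y$ gives
$$2v_N\log(N+1)\ge EW^2/72-C(1+\gamma)(1+EW)\log N.$$
Since $v_N\le1+EW$, the bound on $EW^2$ follows. ∎

Thus $EW^2=e^{o(\lambda)}$. The nonnegative process $\log\sum_i2\cosh X_i(t)$ has drift at most $1+W_t$. By optional stopping, the event
$$\mathcal E=\{|X_i(t)|\le e^\lambda\text{ for all }i\text{ and }0\le t\le\lambda\}$$
holds w.o.p.

The next lemma shows that the fittest individual is not isolated.

**Lemma 2.** *Let $\eta>0$.*

(i) *There is $\epsilon>0$ such that w.o.p. $\sup_{0\le t\le\epsilon\lambda}R_t\le R_0+\eta\lambda^2$.*

(ii) *W.o.p. at least $e^{3\lambda^2}$ individuals lie within $\eta\lambda^2$ of $R_0$ at time 0.*

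*Proof.* Let $h=\epsilon\lambda$, where $\epsilon(\eta^{-2}+14\eta)=1/4$. For an integer $x_0$, let $B$ be the set of individuals in $[x_0,x_0+1)$ at time 0, and put $n_t=|B_t|$. On $\mathcal E$ only $O(e^\lambda)$ values of $x_0$ occur, so we may take a union bound over $x_0$ in each step.

*Step 1: confinement.* Let $\theta=\lambda/\eta$ and $f_i=\cosh(\theta(X_i-x_0))$. Let $\bar f$ be the average of $f_i$ over $B_t$, with $\bar f=0$ after extinction.

The total rates at which $i\in B_t$ replaces an outsider, or is replaced by one, are 1-Lipschitz functions of $X_i$. These events change $\bar f$ by $(f_i-\bar f)/(n+1)$ and $-(f_i-\bar f)/(n-1)$ respectively, except for extinction, which lowers $\bar f$. Since $\sum(f_i-\bar f)=0$ and $\sum|f_i-\bar f|\le2n\bar f$, they contribute at most $6\operatorname{diam}(B_t)\bar f$ to the drift. Replacements within $B_t$ contribute at most $\operatorname{diam}(B_t)\bar f$.

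So, until a member reaches distance $\eta\lambda^2$ from $x_0$, the drift is at most $(\eta^{-2}+14\eta)\lambda^2\bar f$. At that time $\bar f\ge e^{\lambda^3}/(2N)$. This occurs before $h$ with probability at most $2Ne^{\theta-3\lambda^3/4}\le1/N$, which proves (i).

*Step 2: a dichotomy.* Put $y=x_0-2\eta\lambda^2$ and $J_t=N^{-1}\sum_i\log(1+e^{X_i(t)-y})$. By (1), $J$ has nonnegative drift. By (2), its quadratic variation on $\mathcal E$ is at most $e^{O(\lambda)}/N$.

Hence, on $\mathcal E$ and except with probability $e^{O(\lambda)}/N$, if $J$ reaches 2 by time $h$ then $J_h\ge1$. Since $\log2<1$, at least $Ne^{-O(\lambda)}$ individuals then lie above $y$ at time $h$.

While $J<2$ and the family is confined, the rates $\rho_\pm$ at which $n_t$ increases and decreases satisfy
$$\rho_+-\rho_-\ge\kappa n,\qquad \gamma n(1-n/N)\le\rho_-\le(\gamma+2)n,$$
where $\kappa=\eta\lambda^2-2$.

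*Step 3: a surviving family is large.* Let $n_*=\lceil4(\gamma+2)/\kappa\rceil$, let $H_n$ be the harmonic numbers, and put $H=H_{n_*}=o(\lambda)$. Define
$$\Delta_n=H_n\quad(n\le n_*),\qquad \Delta_n=H\frac{n_*(n_*+1)}{n(n+1)}\quad(n\ge n_*).$$
Let $F(0)=0$ and $F(n)=\sum_{j\ge n}\Delta_j$ for $n\ge1$. Then $F\le2n_*H$, and $F(n)=(n+1)\Delta_n\ge2n_*H/n$ for $n\ge n_*$.

Under the bounds of Step 2, the drift of $F(n_t)$ is at most $-\kappa n\Delta_n-\rho_-(\Delta_n-\Delta_{n-1})$. For $1\le n\le n_*$ this is at most $-\kappa-\gamma/2\le-\kappa n_*/8$. For $n>n_*$ it is at most $-\kappa n\Delta_n/2$. In both cases it is at most $-\kappa F(n)/(16H)$.

Therefore the probability that those bounds hold up to time $h$ and $1\le n_h\le e^{3\lambda^2}$ is at most
$$\exp\big(3\lambda^2-\kappa h/(16H)\big)\le e^{-\lambda^2}.$$

Apply the three steps to the family containing the fittest individual at time $h$. In either case of Step 2, at least $e^{3\lambda^2}$ individuals lie within $3\eta\lambda^2$ of $R_h$. Since $\eta$ is arbitrary, stationarity gives (ii). ∎

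## 3. The speed and the shape

The *Gibbs measure at $\theta$* gives individual $i$ the weight $e^{\theta X_i-\Lambda(\theta)}$. Its variance is $k_t(\theta)=\Lambda_t''(\theta)$ and its entropy is $S_t(\theta)=\Lambda_t(\theta)-\theta\Lambda_t'(\theta)$. For $\theta\ge0$,
$$0\le\Lambda_t(\theta)-\theta R_t\le S_t(\theta)=\log N-\int_0^\theta u\,k_t(u)\,du.\tag{4}$$
We will show that $k_t$ is close to
$$k^*(u)=2(\lambda-u)_+,\qquad\text{for which}\qquad\int_0^\infty u\,k^*(u)\,du=\log N.$$

### 3.1 Conservation while the entropy is positive

A superscript $B$ restricts a sum to $B_t$. We omit it for the whole population. Define
$$w_i(t,T)=\frac1N\exp\Big(A_t+(T-t)X_i(t)+\frac{(T-t)^3}3\Big),\qquad M_t^B(T)=\sum_{i\in B_t}w_i(t,T).$$
With $y=x+(T-t)^2$, call $\chi(t,x)$ *admissible* if it is one of
$$1,\qquad y,\qquad y^2-2t,\qquad e^{\mathrm iqy+q^2t}\quad(|q|\le1).$$
By (1), $\sum_{B_t}\chi w_i$ is then a local martingale in $t$.

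The following $\mathcal F_0$-measurable quantity is the value that $S_t^B(T-t)$ would take without noise:
$$\Sigma^B(t,T)=S_0^B(T)+t(\Lambda_0^B)'(T)-\Lambda_0(t)+\log N-t(T-t)^2.\tag{5}$$
For the whole population, differentiating in $T$ gives
$$\Sigma(t,T)=\log N-\int_t^T(u-t)\big(k_0(u)+2t\big)\,du.\tag{6}$$

**Lemma 3.** *Fix $\delta\in(0,1)$. Let $0\le r\le r'\le T\le\lambda$ and $\sigma\ge\lambda^2$. Let $B\neq\emptyset$ be an $\mathcal F_0$-measurable set of individuals at time 0, let $B'\subset B_r$ be $\mathcal F_r$-measurable, and let $\chi$ be admissible. On the event*
$$\mathcal E\cap\{\Sigma^B(t,T+\delta\lambda)\ge\sigma\text{ for all }t\in[r,r']\},$$
*except with probability $e^{-\delta\sigma/9}$, the process $\sum_{B_t'}\chi w_i(t,T)$ stays within $e^{-\delta\sigma/16}M_0^B(T)$ of its value at time $r$ throughout $[r,r']$.*

*Proof.* Put $\varsigma=\delta\sigma/8$ and $T'=T+\delta\lambda$. On $\mathcal E$, except with probability $e^{-\varsigma+O(\lambda)}$, we have for all $t\in[0,\lambda]$
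$$M^B_t(T)\le e^\varsigma M_0^B(T),\qquad M^B_t(T')\le e^\varsigma M_0^B(T'),\qquad e^{A_t}=M_t(t)\le e^\varsigma M_0(t).$$
The first two are maximal inequalities. For the third, use Markov's inequality on a grid of $e^{O(\lambda)}$ times, noting that $A_t$ and $\log M_0(t)$ are $2e^\lambda$-Lipschitz on $\mathcal E$.

Fix $t\in[r,r']$ and consider the convex function
$$\hat\Lambda(\theta)=\Lambda_0^B(t+\theta)-\Lambda_0(t)+\log N+t\theta(t+\theta).$$
It satisfies $\hat\Lambda(\theta)-\theta\hat\Lambda'(\theta)=\Sigma^B(t,t+\theta)$. With $L=A_t-\log M_0(t)\le\varsigma$,
$$\log\frac{w_i(t,t+\theta)}{M_0^B(t+\theta)}=L+\theta X_i(t)-\hat\Lambda(\theta).$$

Take $\theta=T-t$ and $\theta'=T'-t$. For $i\in B_t$ we have $L+\theta'X_i\le\varsigma+\hat\Lambda(\theta')$. Interpolating with $L\le\varsigma$ gives $L+\theta X_i\le\varsigma+(\theta/\theta')\hat\Lambda(\theta')$. By convexity,
$$\hat\Lambda(\theta)-\frac\theta{\theta'}\hat\Lambda(\theta')\ge\frac{\theta'-\theta}{\theta'}\Sigma^B(t,T')\ge\frac{\delta\sigma}2.$$
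Thus $w_i(t,T)\le e^{\varsigma-\delta\sigma/2}M_0^B(T)$, and so $\sum_{B_t}w_i^2\le e^{-\delta\sigma/4}M_0^B(T)^2$.

By (2), the quadratic variation of our process is at most $e^{-\delta\sigma/4+O(\lambda)}M_0^B(T)^2$. Stop the process when this bound is reached and apply Doob's inequality. ∎

Take $\chi=1,\ y,\ y^2-2t$. The lemma then says that $k_t(T-t)-2t$ is constant on $[r,r']$ up to $o(1)$, provided its error bound is at most $e^{-c\lambda^2}M_r(T)$.

### 3.2 A Lyapunov functional

**Proposition 4.** *W.o.p., $\int_0^\infty u\,|k_0(u)-k^*(u)|\,du=o(\lambda^3)$.*

*Proof.* Let
$$\mathcal D_t=\int u\,(k^*-k_t)_+\,du=\log N-\int u\,(k_t\wedge k^*)\,du.$$
By (4), $\int u(k_t-k^*)_+\,du\le\mathcal D_t$. Fix a small $\epsilon>0$ and put $h=\epsilon\lambda$. We claim that w.o.p.
$$\mathcal D_h\le(1-\epsilon)\mathcal D_0+5\epsilon^2\lambda^3.\tag{7}$$
Since $\mathcal D\le\log N$, finitely many iterations and stationarity then give $\mathcal D_0\le6\epsilon\lambda^3$ w.o.p., which proves the proposition.

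Let $T_*$ be the largest $T\in[h,\lambda]$ with $\Sigma(h,T)\ge4\lambda h^2$. It exists because $\Sigma(h,\cdot)$ decreases from $\Sigma(h,h)=\log N$. By (5), $\partial_t^2\Sigma^B(t,T)\le4\lambda$ for $T\le\lambda$. Hence, for $0\le t\le h$,
$$\Sigma^B(t,T)\ge(1-t/h)S_0^B(T)+(t/h)\Sigma^B(h,T)-2\lambda ht.\tag{8}$$

Fix $\delta>0$ much smaller than $\epsilon^2$. Consider $T\ge h$ with $T':=T+\delta\lambda\le T_*$.

*Case 1: $S_0(T')\ge2\lambda^2$.* By (8), $\Sigma(t,T')\ge\lambda^2$ on $[0,h]$. Lemma 3 gives
$$k_h(T-h)=k_0(T)+2h+o(1).$$

*Case 2: $S_0(T)<2\lambda^2$.* Put $\eta=\epsilon\delta^2/16$. By Lemma 2, w.o.p. there is a set $B$ lying in a unit interval within $\eta\lambda^2$ of $R_0$, with $\log|B|\ge3\lambda^2-3\log\lambda$. Then
$$S_0^B(T')\ge\log|B|-\lambda\ge2\lambda^2>S_0(T'),\qquad(\Lambda_0^B)'(T')\ge\Lambda_0'(T')-\eta\lambda^2.$$
So $\Sigma^B(h,T')\ge3\lambda h^2$ by (5), and $\Sigma^B(t,T')\ge\lambda^2$ on $[0,h]$ by (8). Lemma 3 for $B$, together with (4), gives
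$$M_t(T)\ge\tfrac12M_0^B(T)\ge\tfrac12e^{-\eta\lambda^3}M_0(T)\qquad(0\le t\le h).$$

For the whole population, (8) gives $\Sigma(t,T')\ge2\epsilon\delta\lambda^3$ on $[\delta\lambda,h]$. Lemma 3 applies on this interval with error $e^{-2\eta\lambda^3}M_0(T)$, which is exponentially smaller than $M_{\delta\lambda}(T)$. Since variances are nonnegative,
$$k_h(T-h)\ge2h-2\delta\lambda-o(1).$$

*Summing over $T$.* On $\mathcal E$ and the event of Lemma 2, these conclusions fail for a given $T$ with probability at most $e^{-c\lambda^2}$. By Fubini, w.o.p. they fail on a set of measure at most 1. The values $T\in[h,T_*]$ covered by neither case have measure at most $2\delta\lambda$. By (4), the integral of $Tk_0(T)$ over Case 2 is at most $2\lambda^2$.

Since $k^*(T-h)=k^*(T)+2h$ for $h\le T\le\lambda$, we obtain
$$\mathcal D_h\le\log N-\int_h^{T_*}(T-h)\big((k_0\wedge k^*)(T)+2h\big)\,dT+C\delta\lambda^3.$$

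If $T_*=\lambda$, substitute $\log N\le\int_h^\lambda(T-h)(k^*+2h)\,dT+\lambda h^2$. If $T_*<\lambda$, substitute $\log N=\int_h^{T_*}(T-h)(k_0+2h)\,dT+4\lambda h^2$, which is (6). The integral that remains is, respectively,
$$\int_h^{T_*}(T-h)(k^*-k_0)_+\,dT\qquad\text{or}\qquad\int_h^{T_*}(T-h)(k_0-k^*)_+\,dT.$$
Each is at most $(1-\epsilon)\mathcal D_0$, because $T-h\le(1-\epsilon)T$. This proves (7). ∎

### 3.3 Proof of (a) and (b)

We have $\Lambda_0(\theta)-\theta R_0=S_0(\infty)+\int_\theta^\infty(u-\theta)k_0(u)\,du$. So Proposition 4 and (4) give, w.o.p. and uniformly in $\theta\ge0$,
$$\Lambda_0(\theta)=\theta R_0+\tfrac13(\lambda-\theta)_+^3+o(\lambda^3).\tag{9}$$

Fix $\delta\in(0,1/4]$. By (6) and Proposition 4, there is a w.o.p. event $\mathcal E_\delta\subset\mathcal E$ on which $\Sigma(t,T+\delta\lambda)\ge c(\delta)\lambda^3$ for all $0\le t\le T\le(1-2\delta)\lambda$.

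Apply Lemma 3 on $[0,T]$ and divide by its conclusion for the whole population with $\chi=1$. For each such $T$, each $\mathcal F_0$-measurable $B'$ and each admissible $\chi$,
$$\Big|\frac1N\sum_{i\in B'_T}\chi(T,X_i(T))-\sum_{i\in B'}\chi(0,X_i(0))\,e^{TX_i(0)-\Lambda_0(T)}\Big|\le N^{-c}.\tag{10}$$
This holds on $\mathcal E_\delta$ except with probability $N^{-c}$, where $c>0$ depends only on $\delta$.

Define the $\mathcal F_0$-measurable function $\bar m(T)=\Lambda_0'(T)+T^2$. Then w.o.p.
$$m_T=\bar m(T)+O(N^{-c}),\qquad V_T=k_0(T)+2T+o(1).\tag{11}$$
By (10) and Fubini, there is an absolute constant $c_0>0$ such that w.o.p.
$$\int_0^{\lambda/2}|m_t-\bar m(t)|\,dt\le N^{-c_0}.\tag{12}$$

For $T\in[\lambda/4,3\lambda/4]$, Proposition 4 gives $R_0-\Lambda_0'(T)=\int_T^\infty k_0=(\lambda-T)^2+o(\lambda^2)$. Thus
$$m_T=R_0-\lambda^2+2\lambda T+o(\lambda^2).$$
Subtracting two such relations and using stationarity gives $m_t=2\lambda t+o(\lambda^2)$ for each $t\in[0,\lambda/2]$. It follows that $R_0=\lambda^2+o(\lambda^2)$.

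The process $m$ has nonnegative drift, and its quadratic variation on $\mathcal E$ is at most $e^{O(\lambda)}/N$. Using this, Lemma 2(i) and a finite grid of times, we get, w.o.p. and uniformly on $[0,\lambda/2]$,
$$m_t=2\lambda t+o(\lambda^2),\qquad R_t\le\lambda^2+2\lambda t+o(\lambda^2).\tag{13}$$

*Speed.* Since $EW^2=e^{o(\lambda)}$, Cauchy–Schwarz gives $E(R-m)\sim\lambda^2$. Lemma 1 with $\theta=\lambda$ yields $EV=v_N\le(2+o(1))\lambda$. By (11), with $\delta$ arbitrarily small, $V\ge(2-o(1))\lambda$ w.o.p. Hence $v_N\sim2\lambda$ and $V/(2\lambda)\to1$ in $L^1$.

*Gaussian limit.* Take $T=(1-2\delta)\lambda$. By (11), $k_0(T)/\lambda\to4\delta$ in probability. By (10),
$$\frac1N\sum_je^{\mathrm iq(X_j(T)-m_T)}=e^{-Tq^2}\big(1+O(q^2k_0(T))\big)+o(1).$$
Put $q=q_0/\sqrt{2\lambda}$, use stationarity, and let $\delta\downarrow0$. The empirical characteristic function converges in probability to $e^{-q_0^2/2}$.

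*Tail.* By (9), $\lambda^{-3}\Lambda_0(\lambda\vartheta)\to\vartheta+(1-\vartheta)^3/3$ for $0<\vartheta<1$. This limit is smooth and strictly convex, with derivative $y$ at $\vartheta=1-\sqrt{1-y}$. Chernoff's inequality at this $\vartheta$ gives the upper bound in (b). At a slightly larger $\vartheta$, Chernoff's inequality shows that the Gibbs measure concentrates just above $y\lambda^2$, which gives the lower bound. ∎

## 4. The front as a branching process

Let $\varepsilon_0>0$ be a small absolute constant, chosen in Lemma 7. Fix $T/\lambda\in(1,1+3\varepsilon_0]$ and put
$$t_1=4\varepsilon_0\lambda,\qquad\theta=T-t_1,\qquad p(t)=\min(\lambda,T-t),\qquad\ell(t)=\lambda^2+2\int_0^tp.$$
A *Gibbs sample* is an individual at time $t_1$, chosen with probability proportional to $e^{\theta X_i(t_1)}$.

**Lemma 5.** *W.o.p. the ancestral path of a Gibbs sample is within $o(\lambda^2)$ of $\ell$, uniformly on $[0,t_1]$.*

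*Proof.* Fix $\delta\in(0,1)$. Using (9) at $\lambda$ and at $(1-\sqrt\delta)\lambda$ gives w.o.p.
$$\sum_ie^{\lambda X_i(0)}=e^{\lambda^3(1+o(1))},\qquad\sum_{X_i(0)\le(1-\delta)\lambda^2}e^{\lambda X_i(0)}\le e^{\lambda^3(1-\frac23\delta^{3/2}+o(1))}.\tag{14}$$
By (9) at time $t_1$ and (13), w.o.p. $A_{t_1}+\Lambda_{t_1}(\theta)=\Theta+o(\lambda^3)$, where
$$\Theta=\lambda t_1^2+\theta(\lambda^2+2\lambda t_1)+\tfrac13(\lambda-\theta)^3=\lambda^3+\int_0^{T-\lambda}\ell+\int_0^{t_1}p^2.$$

Let $\Gamma$ be the set of paths that stay below $\ell+\epsilon\lambda^2$ on $[0,T-\lambda]$ and differ from $\ell$ by more than $2\delta\lambda^2$ somewhere on $[0,t_1]$. By (13), w.o.p. every ancestral path meets the first condition. Integration by parts gives
$$\int_0^{t_1}Y+\theta Y_{t_1}=\lambda Y_0+\int_0^{T-\lambda}Y+\int_0^{t_1}p\,dY.$$
The density $\exp(\int p\,dY-\int p^2)$ gives $Y$ the drift $2p$. Hence, by (3),
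$$E\Big[e^{A_{t_1}}\sum_ie^{\theta X_i(t_1)}1_\Gamma\,\Big|\,\mathcal F_0\Big]\le e^{\Theta-\lambda^3+\epsilon\lambda^3}\sum_ie^{\lambda X_i(0)}\,\mathbf P_{X_i(0)}\Big(\sup_{t\le t_1}|Y_t-\lambda^2|>2\delta\lambda^2\Big).$$

If $|X_i(0)-\lambda^2|\le\delta\lambda^2$, the last probability is at most $2e^{-\delta^2\lambda^3/2}$. The other terms are controlled by (13) and (14). For small $\epsilon$, the right side is therefore w.o.p. at most $e^{\Theta-c(\delta)\lambda^3}$. Markov's inequality completes the proof. ∎

Fix a smooth convex function $\varphi$ with $\varphi(y)=1$ for $y\le0$ and $\varphi(y)=y$ for $y\ge2$. Given $\mathcal F_0$, consider a binary branching Brownian motion (BBM) $\hat X$ with motion generator $\partial_x^2$ and with birth and death rates
$$b(t,x)=\gamma+\varphi(x-\bar m(t)),\qquad d(t,x)=b(t,x)-(x-\bar m(t)).$$
Note that $b\ge1$, $0\le b'\le1$ and $d\ge0$. The rates grow at most linearly, so the expected number of particles born by time $t_1$ is finite. Put $Z=\sum_je^{\theta\hat X_j(t_1)}$, and define Gibbs samples from $\hat X$ as above.

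**Lemma 6.** *For small $\varepsilon_0$, the Moran process and such a BBM can be coupled on $[0,t_1]$, independently of $T$, so that each is Markov in their joint filtration $(\mathcal G_t)$ and the following holds. W.o.p. $|\log Z|\le2\lambda^3$, and $n$ independent Gibbs samples from each process can be coupled to have the same ancestral lines w.o.p.*

*Proof.* Fix $\eta>0$ with $6\eta<\min(c_0,1/2)$, and let $y=(1-\eta)\lambda^2$. Start the BBM from the individuals above $y$. The *head* of either process consists of the particles whose ancestral paths have stayed above $y$ since time 0.

W.o.p. $\sup_{t\ge0}M_t(\lambda)\le e^\lambda M_0(\lambda)$. With (9) and (13), this bounds the number of Moran individuals above $y$, for all $t\le t_1$, by
$$e^{(\eta+8\varepsilon_0+o(1))\lambda^3}\le N^{6\eta}.$$

On $\mathcal E$, a head individual at $x$ therefore replaces non-head individuals at rate $\gamma+x-m_t+O(N^{6\eta-1+o(1)})$. It is replaced by them at rate $\gamma+O(N^{6\eta-1+o(1)})$. Replacements within the head have total rate at most $N^{12\eta-1+o(1)}$. Above $y$, the BBM rates are w.o.p. exactly $\gamma+x-\bar m(t)$ and $\gamma$.

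Pair the two heads. Give paired particles the same Brownian increments, and let their births and deaths occur together at the smaller of the two rates. After a first mismatch, run the processes independently. By (12), the integrated rate of mismatch is w.o.p. at most $N^{-c}$. So the heads agree on $[0,t_1]$ w.o.p.

By Lemma 5, the Moran head carries all but a fraction $e^{-c\lambda}$ of the total weight $e^{\Lambda_{t_1}(\theta)}=e^{(1+O(\varepsilon_0))\lambda^3}$, w.o.p.

By the many-to-one formula and Girsanov's theorem, the BBM weight outside the head has conditional mean
$$e^{-\int_0^{t_1}\bar m+(T^3-\theta^3)/3}\sum_{X_i(0)>y}e^{TX_i(0)}P_i.$$
Here $P_i\le e^{-\lambda(X_i(0)-y)}$ is the probability that Brownian motion from $X_i(0)$, with drift $2(T-t)\ge\lambda$, reaches $y$ by time $t_1$. Split the sum at $(1-\eta/2)\lambda^2$ and use (14) and $\bar m\ge0$. The mean is w.o.p. at most $e^{(1-c(\eta)+C\varepsilon_0)\lambda^3}$. For small $\varepsilon_0$ this is exponentially smaller than the weight of the head. ∎

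## 5. The trunk of a Poisson sample

In this section $\bar m$ is an arbitrary smooth deterministic function. Let $f$ be smooth and positive, with $0\le f'\le\lambda f$. Give each BBM particle at time $t_1$ a Poisson number of marks with mean $f(\hat X_j(t_1))$. Let $u(t,x)$ be the probability that a particle at $(t,x)$ has a marked descendant. Then
$$\partial_tu+u''+(x-\bar m)u-bu^2=0,\qquad u(t_1,\cdot)=1-e^{-f}.$$
With $\mathcal L=\partial_t+\partial_x^2+(x-\bar m)-2bu$, we have
$$\mathcal Lu=-bu^2,\qquad\mathcal Lu'=-(1-b'u)u.\tag{15}$$

The function $g=u'/u$ is smooth and satisfies $0\le g\le2\lambda$. To see this, first replace $x-\bar m$ in the rates by a smooth bounded truncation with slope in $[0,1]$. Then $-u\le\mathcal Lu'\le0$ and $\mathcal L((\lambda+t_1-t)u)\le-u$. The maximum principle gives $0\le u'\le(\lambda+t_1-t)u$. Non-explosion and local parabolic estimates allow the truncation to be removed.

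The *trunk* from $(s,x)$, with law $\mathbb P_{s,x}$, is the diffusion
$$d\xi_t=2g(t,\xi_t)\,dt+\sqrt2\,d\beta_t,\qquad\xi_s=x,$$
together with a killing time $\tau$ of rate $(bu)(t,\xi_t)$. Here $\beta$ is a standard Brownian motion, and $\tau=\infty$ if no killing occurs by $t_1$. Girsanov's theorem gives, for functionals $H$ of the path on $[s,t]$,
$$u(s,x)\,\mathbb E_{s,x}[H(\xi);\tau>t]=\mathbf E_{s,x}\Big[H(Y)\,u(t,Y_t)\,e^{\int_s^t(Y-\bar m-2bu)}\Big].\tag{16}$$

By the many-to-one formula, the right side describes the event that exactly one particle at time $t$ has marked descendants, with $H$ applied to its path. Indeed, side branches arise at rate $2b$, and each is unmarked with probability $1-u$. So, given that there is a mark, the common ancestral line of all marks is the trunk, and $\tau$ is the time at which that line branches.

The killed trunk has space-time generator $\psi\mapsto u^{-1}\mathcal L(u\psi)$. By (15),
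$$g(t,\xi_t)1_{\{\tau>t\}}+\int_s^{t\wedge\tau}(1-b'u)\,dr\quad\text{is a martingale}.\tag{17}$$
Moreover $0\le\mathbb E\int_s^{t\wedge\tau}b'u\le\mathbb E\int_s^{t\wedge\tau}bu\le1$. This is the relation between speed and lifetime mentioned in Section 1.3.

When $f=ze^{\theta x}$, put $a=z\partial_zu/u$. This is the probability of exactly one mark, given at least one. Since $a(t_1,\cdot)=g(t_1,\cdot)/\theta$,
$$a(s,x)=\theta^{-1}\,\mathbb E_{s,x}[g(t_1,\xi_{t_1});\tau>t_1].\tag{18}$$

Let $s<t_2\le t_1$ be fixed multiples of $\lambda$, with $0\le s<T-\lambda$. Choose $\epsilon_1>0$ with $s+4\epsilon_1\lambda\le\min(t_2,T-\lambda)$. The data $\bar m,f,x$ may depend arbitrarily on $N$. Say that the trunk *follows $\ell$* if
$$\lambda^{-2}\sup_{s\le t\le\tau\wedge t_2}|\xi_t-\ell(t)|\to0\quad\text{in probability}.$$
Say that it is *regular* if, in addition, $g(s,x)/\lambda\to1$.

**Lemma 7.** *Suppose the trunk follows $\ell$.*

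(i) *For $0<\epsilon\le3\epsilon_1$,*
$$\mathbb P(\tau>s+\epsilon\lambda)=e^{-\epsilon}g(s,x)/\lambda+o(1).$$
*In particular, $g(s,x)\le\lambda+o(\lambda)$.*

(ii) *If $f=ze^{\theta x}$ and $t_2=t_1$, then*
$$a(s,x)=\alpha\,g(s,x)/\lambda+o(1),\qquad\alpha:=e^{-(T-\lambda-s)/\lambda}.$$

(iii) *Suppose the trunk is regular. Uniformly in $s\le t_0\le t\le s+2\epsilon_1\lambda$, and in events $F\subset\{\tau>t_0\}$ determined by time $t_0$,*
$$\mathbb P(F,\tau>t)=e^{-(t-t_0)/\lambda}\mathbb P(F)+o(1),\qquad\mathbb E\big[|g(t_0,\xi_{t_0})-\lambda|;\tau>t_0\big]=o(\lambda).$$

*Proof.* Take any sequence of times $t_0\in[s,s+2\epsilon_1\lambda]$ and such events $F$. For $t\in[t_0,t_2]$ put
$$H(t)=\mathbb P(F,\tau>t),\qquad G(t)=\mathbb E[g(t,\xi_t);F,\tau>t].$$
By (17),
$$G(t)=G(t_0)-\int_{t_0}^tH+O(1).$$
On $F$, the increment of $\xi-\ell$ over $[t_0,t\wedge\tau]$ is $o(\lambda^2)$ in probability and $O(\lambda^2)$ in $L^2$. Taking its expectation gives
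$$\int_{t_0}^t(G-pH)=o(\lambda^2).$$

Divide time, $G$ and $p$ by $\lambda$. Along a subsequence, the monotone functions $H$ converge almost everywhere and $G$ converges uniformly. The limits satisfy $G'=-H$ and $G=pH$ almost everywhere, so $G'=-G/p$. Therefore
$$G(t)=G(t_0)\exp\Big(-\int_{t_0}^t\frac{dr}{p(r)}\Big)+o(\lambda).\tag{19}$$
By monotonicity, $H(t)=G(t)/p(t)+o(1)$ whenever $t$ is at distance of order $\lambda$ from both endpoints.

Taking $t_0=s$ and $F$ the whole space gives (i). Part (ii) follows from (18) and (19), because $\int_s^{t_1}dr/p=(T-\lambda-s)/\lambda+\log(\lambda/\theta)$.

For (iii), part (i) and monotonicity give $\mathbb P(\tau>t)=e^{-(t-s)/\lambda}+o(1)$ uniformly on $[s,s+3\epsilon_1\lambda]$. So $|H(t_0+\epsilon\lambda)-\mathbb P(F)|\le\epsilon+o(1)$ for small $\epsilon$. Comparing with (19) and letting $\epsilon\downarrow0$ gives $G(t_0)=\lambda\mathbb P(F)+o(\lambda)$. This proves the first claim. For the second, take $F=\{\tau>t_0,\ \pm(g(t_0,\xi_{t_0})-\lambda)>0\}$. ∎

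The next lemma will show that the law of an ancestor at the front does not depend on when its descendants are sampled.

**Lemma 8.** *Suppose the trunks from $(s,x_1)$ and $(s,x_2)$ are regular. Let $\hat u$ correspond to a mark intensity $\hat f\le f$ of the same type. Then*
$$\frac{\hat u}u(s,x_1)-\frac{\hat u}u(s,x_2)\to0.$$

*Proof.* Assume $x_1\le x_2$. Run independent trunks $(\xi^1,\tau_1)$ and $(\xi^2,\tau_2)$ from these points. Let $\sigma$ be the first meeting time of the diffusions, and put $\varrho=\sigma\wedge\tau_1\wedge\tau_2$. Fix $0<\epsilon\le\epsilon_1$.

*Step 1: anti-concentration.* Along either trunk, Itô's formula gives
$$d\log u(t,\xi_t)=(g^2-\xi_t+\bar m+bu)\,dt+\sqrt2\,g\,d\beta_t.$$
Let $t\in[s+1,s+\epsilon\lambda]$ and $h=L/\lambda^2$, with $L$ fixed. By Lemma 7(iii), the integrals of $|g^2-\lambda^2|$, $(g-\lambda)^2$ and $bu$ over $[t-h,t]$, stopped at $\tau$, tend to zero in mean. So, on $\{\tau>t\}$,
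$$\log u(t,\xi_t)=J+\sqrt2\,\lambda(\beta_t-\beta_{t-h})+o_P(1),$$
where $J$ is determined by time $t-h$. The Gaussian term has variance $2L$, and $L$ is arbitrary. Hence, for every $K$ and uniformly in such $t$,
$$\sup_{y>0}\mathbb P\big(\tau>t,\ y\le u(t,\xi_t)\le Ky\big)\to0.\tag{20}$$

*Step 2: the lower trunk is not killed first.* On the event $\{\varrho=\tau_1\le s+\epsilon\lambda\}$ we have $\xi^1\le\xi^2$ at time $\tau_1$. Recall that $b$ and $u$ are nondecreasing in $x$.

The part of this event on which $u(\tau_1,\xi^2_{\tau_1})>Ku(\tau_1,\xi^1_{\tau_1})$ has probability at most
$$\frac1K\,\mathbb E\int_s^{\tau_2\wedge t_1}(bu)(t,\xi_t^2)\,dt\le\frac1K.$$
The rest has probability $o(1)$: condition on the first trunk, and use (20) and $\mathbb P(\tau_1\le s+1)\to0$. Thus $\mathbb P(\varrho=\tau_1\le s+\epsilon\lambda)\to0$.

*Step 3: the trunks meet.* Let $\eta=\epsilon/k$ for a large integer $k$. By independence and Lemma 7(iii),
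$$\mathbb P\big(|\tau_1-\tau_2|\le\eta\lambda,\ \tau_1\vee\tau_2\le s+2\epsilon\lambda\big)\le2\eta+o(1).$$
If the trunks meet while both are alive, their futures are conditionally independent and identically distributed. By Cauchy–Schwarz,
$$\mathbb P\big(\sigma<\tau_1\wedge\tau_2,\ \sigma\le s+\epsilon\lambda,\ \tau_1\le\sigma+\eta\lambda\big)\le\sqrt{2\eta}+o(1).$$
Combining these bounds with Step 2,
$$\mathbb P(\tau_1\le s+\epsilon\lambda,\ \tau_1\le\varrho+\eta\lambda)\le2\eta+\sqrt{2\eta}+o(1).$$

Let $r_j=s+j\eta\lambda$. The last event contains the disjoint events $\{\varrho>r_j,\ \tau_1\le r_{j+1}\}$ for $0\le j<k$. Condition on the second trunk and apply Lemma 7(iii). Their total probability is at least
$$k(1-e^{-\eta})\,\mathbb P(\varrho>s+\epsilon\lambda)-o(1).$$
Letting $k\to\infty$ gives $\mathbb P(\varrho>s+\epsilon\lambda)\to0$. So, with probability at least $1-2\epsilon-o(1)$, the trunks meet by time $s+\epsilon\lambda$ with both alive.

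*Step 4: conclusion.* The ratio $\rho=\hat u/u\in[0,1]$ satisfies $u^{-1}\mathcal L(u\rho)=-bu\,\rho(2-\rho)\in[-bu,0]$. Optional stopping at $\sigma'=\sigma\wedge(s+\epsilon\lambda)$ gives
$$\big|\rho(s,x_i)-\mathbb E[\rho(\sigma',\xi^i_{\sigma'});\tau_i>\sigma']\big|\le\mathbb P(\tau_i\le\sigma')\le\epsilon+o(1).$$
By Step 3, the two expectations differ by at most $2\epsilon+o(1)$. Let $\epsilon\downarrow0$. ∎

Lemmas 7 and 8 hold for arbitrary sequences of data. By the subsequence principle, they also hold for random data, with hypotheses and conclusions understood in probability.

## 6. The genealogy

At time $t$, the Bolthausen–Sznitman coalescent equals a given partition $\pi$ of $\{1,\dots,n\}$, with block sizes $n_1,\dots,n_k$, with probability [16]
$$\mathsf p_t(\pi)=\frac{(k-1)!\,\alpha^{k-1}}{(n-1)!}\prod_{l=1}^k\prod_{j=1}^{n_l-1}(j-\alpha),\qquad\alpha=e^{-t}.\tag{21}$$

For a probability vector $\omega$, let $\mathrm{BS}^n_t(\omega)$ be the law of the $n$ labels obtained by drawing $\pi$ from $\mathsf p_t$ and giving its blocks independent labels with law $\omega$.

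In the Moran model, sample $n$ individuals uniformly with replacement at time $T$. Let $\mu^n_{s,T}$ be the conditional law, given $\mathcal F_s$, of their ancestors at time $s$. Put $\omega_{s,T}=\mu^1_{s,T}$. Write $\approx$ when the $\ell^1$ distance tends to zero in probability.

**Proposition 9.** *Fix $T/\lambda$ and $\tilde T/\lambda$ in $(1,1+3\varepsilon_0]$. Every subsequence of $N$ has a further subsequence along which, for almost every fixed $s/\lambda\in(0,(T\wedge\tilde T)/\lambda-1)$ and all $n$,*
$$\mu^n_{s,T}\approx\mathrm{BS}^n_{(T-s)/\lambda-1}(\omega_{s,T}),\qquad\max_i\omega_{s,T}(i)\to0,\qquad\omega_{s,T}\approx\omega_{s,\tilde T}.$$

*Proof.* In Steps 1–4 we work with the BBM of Lemma 6, and all limits are in probability.

Let $\Xi$ be the ancestral path of a Gibbs sample. Let $x_i$ be the positions of the particles at time $s$, and let $I$ be the index of the sample's ancestor. For the intensity $f=ze^{\theta x}$, write
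$$u_i(z)=u_z(s,x_i),\qquad a_i(z)=a_z(s,x_i),\qquad Q_i=u_i\prod_{j\ne i}(1-u_j).$$
Thus $Q_i$ is the conditional probability that $i$ is the only marked family, and $\sum_iQ_i\le1$.

A uniformly chosen mark is a Gibbs sample. If only one family is marked, its trunk is part of that sample's ancestral line. So, for every $z$ and $\epsilon$,
$$\sum_iQ_i\,\mathbb P^z_{s,x_i}\Big(\sup_{s\le t\le\tau\wedge t_1}|\xi_t-\ell(t)|>\epsilon\lambda^2\Big)\le P\big(\sup|\Xi-\ell|>\epsilon\lambda^2\,\big|\,\mathcal G_s\big).\tag{22}$$
By Lemmas 5 and 6, the right side has mean at most $e^{-c\lambda}$.

Let $\zeta=\mathsf e/Z$, where $\mathsf e$ is an independent standard exponential variable. Given the BBM, the pair consisting of $\zeta$ and the sampled particle has density $e^{\theta\hat X_j(t_1)}e^{-zZ}$ at $(z,j)$. This is $1/z$ times the probability that there is exactly one mark and it lies on $j$. Hence
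$$P(\zeta\in dz,\ I=i,\ \Xi|_{[s,t_1]}\in\Gamma\mid\mathcal G_s)=Q_i\,\mathbb E^z_{s,x_i}\big[a_z(t_1,\xi_{t_1});\xi\in\Gamma,\tau>t_1\big]\frac{dz}z.\tag{23}$$
In particular, $(I,\zeta)$ has conditional law $Q_ia_i\,dz/z$.

*Step 1: the sampled ancestor is regular.* With probability tending to one, $|\log\zeta|\le3\lambda^3$. This range has $dz/z$-measure $6\lambda^3$.

For every trunk started at time 0, since $b\ge1$,
$$\mathbb P\Big(\int_0^{t_1}u(t,\xi_t)\,dt>\sqrt\lambda,\ \tau>t_1\Big)\le e^{-\sqrt\lambda}.$$
Also,
$$\mathbb P\Big(\Big|\xi_{T-\lambda}-\xi_0-2\int_0^{T-\lambda}g\Big|>\lambda\Big)\le2e^{-\lambda/2}.$$
Both bounds are $o(\lambda^{-3})$. Apply (23) at time 0, and recall that $\Xi$ is within $o(\lambda^2)$ of $\ell$. We get
$$\int_0^{T-\lambda}u_\zeta(s,\Xi_s)\,ds=o(\lambda),\qquad\int_0^{T-\lambda}\big(g_\zeta(s,\Xi_s)-\lambda\big)\,ds=o(\lambda^2).\tag{24}$$

Now fix $s/\lambda$ and integrate (22) against $dz/z$ over the same range. Since $\lambda^3e^{-c\lambda}\to0$, the trunk with parameter $\zeta$ started from $(s,\Xi_s)$ follows $\ell$ up to $t_1$. Lemma 7(i) gives $g_\zeta(s,\Xi_s)\le\lambda+o(\lambda)$. With (24) and bounded convergence, this yields
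$$\int_0^{T-\lambda}|g_\zeta(s,\Xi_s)-\lambda|\,ds=o(\lambda^2).$$

Pass to a subsequence. By Lemma 7(ii), for almost every $s/\lambda$,
$$u_I(\zeta)\to0,\qquad a_I(\zeta)\to\alpha=e^{-(T-\lambda-s)/\lambda}.\tag{25}$$
Arrange the same for $\tilde T$, and fix such an $s/\lambda$.

*Step 2: stable Laplace transforms.* The function
$$\Psi(z)=-\sum_i\log(1-u_i(z))=-\log E[e^{-zZ}\mid\mathcal G_s]$$
is increasing and concave. Since $P(Z=0)\to0$, with probability tending to one there is $z_0$ with $\Psi(z_0)=1$.

Fix $K\ge1$. For $z\le Kz_0$ we have $\sum_iu_i\le K$ and $Q_i\ge e^{-K}u_i$. So (25) gives, for every $\epsilon>0$,
$$\sum_i\int_0^{Kz_0}1_{\{u_i>\epsilon\text{ or }|a_i-\alpha|>\epsilon\}}\,a_iu_i\,\frac{dz}z\to0.\tag{26}$$
Since $a_iu_i\,dz/z=du_i$, it follows that $\max_iu_i(Kz_0)\to0$.

Let $Z_i$ be the contribution of family $i$ to $Z$, so that $u_i(z)=1-E[e^{-zZ_i}\mid\mathcal G_s]$. The inequality $y^ne^{-y}\le n!(1-e^{-y})$ gives
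$$z^n|u_i^{(n)}(z)|\le n!\,u_i(z).\tag{27}$$
In particular, $|z\partial_za_i|\le3$.

For $\epsilon<\alpha/4$, choose a smooth $\chi$ with values in $[0,1]$, equal to 0 within $\epsilon$ of $\alpha$ and to 1 beyond distance $2\epsilon$. Then
$$|z\partial_z(u_i\chi(a_i))|\le C_\epsilon\,a_iu_i1_{\{|a_i-\alpha|>\epsilon\}}.$$
Integrate from $z=0$, use (26), and let $\epsilon\downarrow0$. This gives
$$\sup_{z\le Kz_0}\sum_iu_i|a_i-\alpha|\to0.\tag{28}$$

Put $\omega_i=u_i(z_0)$. Then $\sum_i\omega_i\to1$ and $\max_i\omega_i\to0$. Since $z\partial_z(z^{-\alpha}u_i)=z^{-\alpha}u_i(a_i-\alpha)$,
$$\sum_i|u_i(yz_0)-y^\alpha\omega_i|\to0$$
locally uniformly in $y>0$. By (27), the $y$-derivatives of every order are locally bounded in $\ell^1$. By Taylor's formula they converge as well.

*Step 3: the sampling formula.* Take $n$ independent Gibbs samples. Fix a partition $\pi$ with block sizes $n_1,\dots,n_k$, and distinct indices $i_1,\dots,i_k$. The conditional probability that block $l$ descends from $i_l$ for every $l$ is
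$$E\Big[\prod_l(Z_{i_l}/Z)^{n_l}\,\Big|\,\mathcal G_s\Big]=\int_0^\infty\frac{z^{n-1}}{(n-1)!}\prod_l|u_{i_l}^{(n_l)}(z)|\prod_{j\notin\{i_1,\dots,i_k\}}(1-u_j(z))\,dz.$$

Set $z=yz_0$. By Step 2, on compact ranges of $y$ and in $\ell^1$ over the indices, the integrand is asymptotic to
$$\frac{\alpha^ky^{k\alpha-1}e^{-y^\alpha}}{(n-1)!}\prod_l\Big(\omega_{i_l}\prod_{j=1}^{n_l-1}(j-\alpha)\Big).$$
Its integral over $(0,\infty)$ is $\mathsf p_t(\pi)\prod_l\omega_{i_l}$, with $e^{-t}=\alpha$. These numbers have total mass tending to one, so no mass escapes from compact ranges of $y$. The conditional law of the ancestors is therefore $\approx\mathrm{BS}_t^n(\omega/\sum_i\omega_i)$.

*Step 4: independence of $T$.* Let $u=u_{z_0}$, and let $\tilde u$ be its counterpart for $\tilde T$. Let $U$ correspond to the sum of the two mark intensities, and put $U_i=U(s,x_i)$. Then
$$u\vee\tilde u\le U\le u+\tilde u.$$
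In particular, $\prod_i(1-U_i)\ge e^{-2}-o(1)$.

Inequality (22) holds for $U$ up to time $t_2=T\wedge\tilde T-\lambda$, with the sum of the two deviation probabilities on the right. So the $U$-trunk follows $\ell$ when its starting point is chosen with probability proportional to $U_i$.

By (16),
$$U_i\,\mathbb P^U_{s,x_i}(\tau\le t)=\int_s^t\mathbf E_{s,x_i}\Big[(bU^2)(r,Y_r)\,e^{\int_s^r(Y-\bar m-2bU)}\Big]dr.$$
Using $U^2\le2u^2+2\tilde u^2$ and $U\ge u\vee\tilde u$, we obtain
$$U_i\,\mathbb P^U_{s,x_i}(\tau\le t)\le2\omega_i\,\mathbb P^u_{s,x_i}(\tau\le t)+2\tilde\omega_i\,\mathbb P^{\tilde u}_{s,x_i}(\tau\le t).$$

By (22), (28) and Lemma 7(ii), the $u$-trunk from a point chosen according to $\omega$ is regular. The same holds for $\tilde u$. At $t=s+\epsilon\lambda$, the right side therefore sums to at most $4\epsilon+o(1)$. Since $\epsilon$ is arbitrary, Lemma 7(i) shows that the $U$-trunk from a point chosen proportionally to $U_i$ is regular.

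Apply Lemma 8 to two independent such points:
$$\sum_{i,j}U_iU_j\Big|\frac{\omega_i}{U_i}-\frac{\omega_j}{U_j}\Big|\to0.$$
Thus $\omega\approx(U_i/\sum_jU_j)_i$. The same holds for $\tilde\omega$, so $\omega\approx\tilde\omega$.

*Step 5: return to the Moran model.* Lemma 6 transfers these conclusions to Gibbs samples from the Moran model. For that model, conditioning on $\mathcal G_s$ is the same as conditioning on $\mathcal F_s$.

It remains to replace Gibbs samples at time $t_1$ by uniform samples at time $T$. Apply (10) from time $t_1$, with horizon $\theta\le(1-\varepsilon_0)\lambda$ and $\chi=1$. For any one individual at time $s$, the frequency of its family at time $T$ is within $N^{-c}$ of that family's Gibbs mass at time $t_1$. This holds on a fixed w.o.p. event, except with probability $N^{-c}$.

A union bound gives this simultaneously for the $\lfloor N^{c/2}\rfloor$ fittest individuals at time $s$. By Lemma 5 and part (b), their families carry Gibbs mass $1-o(1)$. Hence the two sampling laws of the time-$s$ ancestor are at $\ell^1$ distance $o(1)$. ∎

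### Proof of (c)

Sample at time 0. Sampling with or without replacement makes no asymptotic difference. It suffices to prove convergence along a further subsequence of any given subsequence.

Let $T_j=-j\varepsilon_0\lambda$ for $j\ge0$. By stationarity and a diagonal argument, we may assume that almost every $s/\lambda<-1$ is *good*. This means that Proposition 9 holds at time $s$ for all pairs of times $T_j$ with $0<T_j-\lambda-s<3\varepsilon_0\lambda$. The corresponding vectors $\omega_{s,T_j}$ are asymptotically equal. Let $\omega_s$ denote one of them.

Take good times $r<s$ with $s-r<\varepsilon_0\lambda$. Let $\mathsf K^n$ be the conditional law, given $\mathcal F_r$, of the time-$r$ ancestors of $n$ independent picks from $\omega_s$. We claim that
$$\mathsf K^n\approx\mathrm{BS}^n_{t'}(\omega_r),\qquad t'=(s-r)/\lambda.\tag{29}$$

Choose $T=T_j$ with $t:=(T-s)/\lambda-1\in(0,\varepsilon_0]$. Write $\pi_*$ for the operation of copying one label to all members of each block of $\pi$. Tracing a sample from $T$ to $s$, and then to $r$, gives
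$$\mu^n_{r,T}\approx\sum_\pi\mathsf p_t(\pi)\,\pi_*\mathsf K^{|\pi|}.$$
Proposition 9 at time $r$ and the Markov property of the coalescent give
$$\mu^n_{r,T}\approx\mathrm{BS}^n_{t+t'}(\omega_r)=\sum_\pi\mathsf p_t(\pi)\,\pi_*\mathrm{BS}^{|\pi|}_{t'}(\omega_r).$$
Only the partition into singletons has $n$ blocks, and its probability is $e^{-(n-1)t}>0$. Induction on $n$ proves (29).

Now take good times $-\lambda>s_1>\dots>s_k$. By inserting more good times, we may assume that all gaps, including $-\lambda-s_1$, are less than $\varepsilon_0\lambda$. We claim that the following hold given $\mathcal F_{s_j}$, up to $o(1)$ in total variation:

1. The ancestral partitions at $s_1,\dots,s_j$ have the joint law of the Bolthausen–Sznitman coalescent at the times $-s_l/\lambda-1$, $l\le j$.
2. Given these partitions, the ancestors of the blocks at time $s_j$ are independent picks from $\omega_{s_j}$.

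For $j=1$ this is Proposition 9. The induction step follows by conditioning on $\mathcal F_{s_{j+1}}$ and applying (29). Distinct blocks receive distinct labels with probability tending to one, because $\max_i\omega_{s_j}(i)\to0$.

Thus the joint distribution function of $(T_{ij}/\lambda-1)_{i<j}$ converges to that of $(T^{\rm BS}_{ij})_{i<j}$ on a dense set of positive arguments. The limiting times are almost surely positive and finite, so (c) follows. ∎
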